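# Homogenization to all orders in a balanced random environment, and the Bourgain–Spencer conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the averaged Green function of the random walk in a uniformly elliptic balanced environment on $\mathbb Z^d$ with a finite range of dependence. We prove that it has a complete asymptotic expansion in powers and logarithms. The first $2d$ terms are those of a differential operator with constant coefficients, and in general the next term is not. The same proof applies to divergence form operators with i.i.d. coefficients, where it establishes the Bourgain–Spencer conjecture at arbitrary ellipticity contrast. The method turns any algebraic rate of homogenization into a perturbation series that is valid to all orders.

## 1 Introduction

Let $d\ge2$. An *environment* $\omega$ assigns a positive diagonal matrix to each site of $\mathbb Z^d$. Its law is $\mathbb P$, with expectation $\mathbb E$. Write
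$$\nabla_iu(x)=u(x+e_i)-u(x),\qquad \nabla_i^*u(x)=u(x-e_i)-u(x),\qquad \nabla_i^2=-\nabla_i^*\nabla_i,$$
and $\nabla^*F=\sum_i\nabla_i^*F_i$. Let $B_r(x)$ be the lattice ball of radius $r$ about $x$, let $B_r=B_r(0)$, and let $\langle x\rangle=1+|x|$.

Our first object is the non-divergence form operator
$$L=\sum_{i=1}^d a_i(x)\nabla_i^2,\qquad a=\frac{\omega}{2\operatorname{tr}\omega}.\tag{N}$$
It generates the balanced random walk $(X_n)$, whose quenched expectation from $x$ is denoted by $E^x_\omega$. In parallel we treat the divergence form operator
$$L=-\nabla^*a\nabla,\qquad a=\omega.\tag{D}$$

**The following assumptions are in force throughout.**

- **(A1)** $\mathbb P$ is translation invariant and has a finite range of dependence. In case (D), the matrices $\omega(x)$ are i.i.d.
- **(A2)** $\kappa I\le a\le\kappa^{-1}I$ for some $\kappa>0$.

In case (N), Lawler [L] proved a quenched invariance principle with a deterministic covariance, which we write as $2\bar a$. Guo, Peterson and Tran quantified the ergodic theorem behind it. We need the following case of their result.

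**Theorem 1.1** ([GPT, Theorem 1.2]). *In case (N) there is $\alpha>0$ such that*
$$\mathbb P\Big(\Big|\frac1n\sum_{i=0}^{n-1}E^0_\omega[a(X_i)]-\bar a\Big|\ge Cn^{-\alpha}\Big)\le Ce^{-c\sqrt n}.$$

In case (D), $\bar a$ denotes the homogenized matrix. It is symmetric and positive definite, but need not be diagonal. Here we use the standard corrector bounds; see [GNO], [N, Section 4] and [DGO]. For each unit vector $e$ there are a random function $\phi$ and a skew-symmetric random matrix field $\sigma$ such that, for all $p<\infty$,
$$\big(a(e+\nabla\phi)-\bar ae\big)_j=\sum_l\nabla_l^*\sigma_{jl},\qquad \|\phi(x)\|_{L^p}+\|\sigma(x)\|_{L^p}\le C_p\log(2+|x|).\tag{1.1}$$

Random fluctuations limit the accuracy of any deterministic approximation to an individual solution. We ask how accurately its mean can be described. Set
$$G_\mu=(\mu-L)^{-1},\qquad \mathcal G_\mu(x)=\mathbb E\,G_\mu(x,0),\qquad G_0=\lim_{\mu\downarrow0}G_\mu .$$
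We identify a convolution operator with its kernel $H$. Its *symbol* is $\hat H(k)=\sum_xH(x)e^{-ik\cdot x}$, for $k\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$.

**Definition 1.2.** A function on $\mathbb R^d\setminus\{0\}$ is *log-homogeneous of degree* $n\in\mathbb Z$ if it is a finite sum $\sum_m f_m(x)(\log|x|)^m$, where each $f_m$ is smooth and positively homogeneous of degree $n$. In the expansions below, each term is log-homogeneous and its subscript is its degree.

- For a kernel $H$, we write $H\sim\sum_{n\ge n_0}H_{-n}$ if $H-\sum_{n<M}H_{-n}=O(|x|^{1/2-M})$ at infinity, for every $M$.
- For $h$ smooth in a punctured neighborhood of $0$, we write $h\sim\sum_{n\ge n_0}h_n$ if $\partial^\gamma(h-\sum_{n<M}h_n)=O(|k|^{M-1/2-|\gamma|})$ at $0$, for every $M$ and every multi-index $\gamma$.

The terms of either expansion are unique.

### 1.1 Main results

All results hold in both cases (N) and (D) unless stated otherwise. No smallness of the disorder is assumed.

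**Theorem 1.3** (Complete expansion). *As $\mu\downarrow0$, $\hat{\mathcal G}_\mu$ converges in $L^2_{\rm loc}(\mathbb T^d\setminus\{0\})$ to a function $\hat{\mathcal G}$ that is smooth away from $0$, and*
$$\hat{\mathcal G}\sim\sum_{n\ge-2}g_n,\qquad g_{-2}(k)=\frac1{k\cdot\bar ak}.$$
*If $d\ge3$, then $\hat{\mathcal G}$ is the symbol of $\mathcal G(x)=\mathbb E\,G_0(x,0)$, and there is a pointwise expansion $\mathcal G\sim\sum_{n\ge d-2}U_{-n}$.*

Near $k=0$, the exact effective operator therefore has a symbol with an expansion
$$\Lambda:=1/\hat{\mathcal G}\sim\sum_{n\ge2}\Lambda_n,\qquad \Lambda_2(k)=k\cdot\bar ak .$$

**Theorem 1.4** (Locality of the first $2d$ terms). *The functions $\Lambda_2,\dots,\Lambda_{2d+1}$ are homogeneous polynomials.*

**Corollary 1.5.** *There is $m<\infty$ such that the following hold.*

*(i) Let $d\ge3$, let $f$ be a Schwartz function, and let $u_R=R^{-2}G_0[f(\cdot/R)]$, so that $-Lu_R=R^{-2}f(\cdot/R)$. Let $\bar u_0,\dots,\bar u_{2d-1}$ be the solutions on $\mathbb R^d$, vanishing at infinity, of*
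$$\Lambda_2(-i\partial)\bar u_0=f,\qquad \Lambda_2(-i\partial)\bar u_j=-\sum_{l=1}^j\Lambda_{l+2}(-i\partial)\bar u_{j-l}.$$
*Then, for $R\ge2$,*
$$\sup_{x\in\mathbb Z^d}\Big|\mathbb Eu_R(x)-\sum_{j=0}^{2d-1}R^{-j}\bar u_j(x/R)\Big|\le C_fR^{-2d}(\log R)^m .$$

*(ii) In case (D), for all $d\ge2$, $\Lambda$ is defined on the whole torus. It is the symbol of $\nabla^*\mathcal A\nabla$ for a matrix kernel $\mathcal A$ satisfying*
$$|\mathcal A(x)|\le C\langle x\rangle^{-3d}\log^m(2+|x|).$$

**Theorem 1.6** (Optimality). *For every $d\ge2$, in both cases, there are i.i.d. environments with contrast arbitrarily close to $1$ for which $\Lambda_{2d+2}$ is not a polynomial.*

For non-divergence form equations, algebraic rates were obtained by Armstrong and Smart [AS] and, on the lattice, in [GPT]. Sharper estimates on correctors and Green functions appear in [AL, AFL]. For i.i.d. balanced environments, Guo and Tran [GT] obtained the rate $R^{-1}$ for the Dirichlet problem when $d\ge3$. Guo, Sprekeler and Tran [GST] improved it to $R^{-3/2}$ for $d=3$ and $R^{-2}\log R$ for $d\ge4$. Those results concern individual solutions, whereas ours concern averages on the whole lattice.

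For (D) at small contrast, Bourgain [B], building on a note of Sigal, proved a bound as in Corollary 1.5(ii) with decay exponent $2d-\varepsilon$. Kim and Lemm [KiL] reached $3d-\varepsilon$ and conjectured that this is essentially optimal. See [KeL, DLP] for further results in that regime.

The Bourgain–Spencer conjecture, formulated by Duerinckx, Gloria and Lemm [DGL], asserts that small contrast is unnecessary. In terms of solutions, ensemble averages should obey higher-order homogenized equations up to order $2d-\varepsilon$. Duerinckx [Du] proved half of this accuracy for Gaussian coefficient fields. Other work on the regularity of averaged Green functions includes [CN, DD, CD].

Theorem 1.4 and Corollary 1.5 prove the conjecture for the averaged operator in Bourgain's i.i.d. lattice setting, with a logarithm in place of the loss $\varepsilon$. We know of no earlier expansion to all orders for either model, even at small contrast.

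The paper is organized as follows. In Section 2 we precondition the Born series by the quenched resolvent at a scale $r$. The new vertices are local at that scale. Theorem 1.1, or (1.1), shows that the $n$-th term is $O(r^{C-cn})$, so finitely many terms give any prescribed algebraic accuracy. In Section 3 we expand these terms as graph sums and match the expansions obtained from different values of $r$. In Section 4 we prove locality. Its source is that an irreducible path must cross between distant endpoints three times.

Several ingredients have precedents. The irreducible expansion and the three crossings come from the perturbative theory [B, KiL]. Coarse-graining to weaken the disorder is central to [BK, SZ], and [SZ] also combines smoothing with weak closeness. Quasi-local effective operators with small fluctuations are used in [FGP]. Section 3.1 adapts Hepp's sector decomposition [H] and the Mellin transform method for Feynman integrals.

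## 2 A perturbation series at arbitrary contrast

Fix $\beta\ge4$. For large $r$ set
$$\lambda=r^{-2},\qquad \rho=\lceil r\log^2r\rceil,\qquad r^{-\beta}\le\mu\le r^{-4},\qquad \theta=1-\mu/\lambda .$$
Constants $C$ may depend on $\beta$ and on the orders of expansions, but never on $r$ or $\mu$.

### 2.1 The preconditioned resolvent identity

Let $\bar L$ be $L$ with $a$ replaced by $\bar a$, and let $\bar G_\mu=(\mu-\bar L)^{-1}$. The symbol $\ell(k)$ of $-\bar L$ is comparable to $|k|^2$ on $[-\pi,\pi]^d$.

Put $b=a-\bar a$ and $T=\lambda G_\lambda$. We factor $T(L-\bar L)=D_1VD_2$ as follows.

- In case (N), take $D_1=I$, $D_2=(\nabla_i^2)_{i\le d}$ and $VF=T\sum_ib_iF_i$.
- In case (D), take $D_1=\nabla^*$, $D_2=\nabla$ and $V=-Qb$, where $Q=I-a\nabla G_\lambda\nabla^*$. The factorization holds because $T=I+LG_\lambda$ gives $T\nabla^*=\nabla^*Q$.

Define
$$S=\theta D_1VD_2\bar G_\mu,\qquad K=\theta D_2\bar G_\mu D_1,\qquad\text{so that}\qquad S^n=\theta D_1V(KV)^{n-1}D_2\bar G_\mu .\tag{2.1}$$

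**Lemma 2.1.** *We have $(I+(\lambda-\mu)G_\mu)(I-S)=I+(\lambda-\mu)\bar G_\mu$.*

*Proof.* The inverse of $I+(\lambda-\mu)G_\mu$ is $I-(\lambda-\mu)G_\lambda$, and the same holds with bars. Also $G_\lambda-\bar G_\lambda=G_\lambda(L-\bar L)\bar G_\lambda$ and $\bar G_\lambda(I+(\lambda-\mu)\bar G_\mu)=\bar G_\mu$. Hence
$$(I-(\lambda-\mu)G_\lambda)(I+(\lambda-\mu)\bar G_\mu)=I-(\lambda-\mu)G_\lambda(L-\bar L)\bar G_\mu=I-S.\qquad\square$$

We record some deterministic bounds. Integration by parts in the Fourier integral gives, for every $j$,
$$|\nabla\nabla e^{t\bar L}\delta_0(x)|\le C_j(1+t)^{-d/2-1}\langle x/\sqrt{1+t}\rangle^{-j}.$$
Let $K^0=\int_0^\infty D_2e^{t\bar L}D_1\,dt$. Integrate in $t$, using $e^{-\mu t}\le C(\mu(1+t))^{-1/2}$ and $1-e^{-\mu t}\le(\mu t)^{1/8}$. This gives
$$|K(x)|+|\nabla\nabla\bar G_\mu(x)|\le\frac{C}{\langle x\rangle^{d}\langle\mu x\rangle},\qquad |K^0(x)|\le \frac C{\langle x\rangle^{d}},\qquad |K(x)-K^0(x)|\le \frac{C\mu^{1/8}}{\langle x\rangle^{d-1/4}}.\tag{2.2}$$

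Let $q=\infty$ in case (N) and $q=2$ in case (D). Let $[F](x)$ be the $\ell^q$ norm of $F$ on $B_r(x)$, taken with respect to normalized counting measure. Put
$$\mathcal EF(x)=r^{-d}\sum_ye^{-c|y|/r}[F](x+y).$$
For every environment satisfying (A2) and every $\nu\in(0,1]$,
$$|G_\nu(x,y)|+|\bar G_\nu(x-y)|\le C\nu^{-1}e^{-c\sqrt\nu|x-y|}.\tag{2.3}$$
Moreover,
$$[Tf]\le C\mathcal Ef\ \ \text{in case (N)},\qquad [\nabla G_\lambda\nabla^*F]+r^{-1}[G_\lambda\nabla^*F]\le C\mathcal EF\ \ \text{in case (D)}.\tag{2.4}$$
In case (N) these follow from the maximum principle, since $Le^{\pm c\sqrt\nu x_i}\le\frac\nu2e^{\pm c\sqrt\nu x_i}$ for small $c$. In case (D) they are the usual energy estimates with exponential weights. The unweighted estimates show that $V$ is bounded on $\ell^q$, uniformly in $r$ and $\omega$.

We next localize $V$. Let $\omega^x$ equal $\omega$ in $B_\rho(x)$ and a fixed admissible matrix elsewhere. Set
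$$\tilde V(x,y)=V_{\omega^x}(x,y)\mathbf 1_{|x-y|<\rho}.$$
This kernel is stationary and depends only on $\omega$ in $B_\rho(x)$. The resolvent identity and (2.3) give
$$|V(x,y)-\tilde V(x,y)|\le Cr^{d+4}e^{-c(\rho+|x-y|)/r}.\tag{2.5}$$
In particular, $\tilde V$ is uniformly bounded on $\ell^q$, so its entries are bounded.

### 2.2 Smallness of the new vertices

Let $w(x)=\langle x/r\rangle^{-d}\langle\mu x\rangle^{-1}$. For random fields $F$ and numbers $\eta$, both depending on $r$ and $\mu$, write $F\prec\eta$ if
$$\|[F](x)\|_{L^p(\mathbb P)}\le C_{p,\varepsilon}\,r^\varepsilon\eta\,w(x)\qquad\text{for all }x\in\mathbb Z^d,\ p<\infty,\ \varepsilon>0 .$$

**Lemma 2.2.** *The relation $F\prec\eta$ is preserved by $K$, $\nabla\nabla\bar G_\mu$, $V$, $\tilde V$, $\mathbb E$, and translations of length $O(r)$. It implies $(V-\tilde V)F\prec r^{-M}\eta$ for every $M$, and*
$$\mathbb E\|F\|_{\ell^1}\le C_\varepsilon r^{d+\varepsilon}\eta .\tag{2.6}$$

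*Proof.* We have $\|w\|_{\ell^1}\le Cr^d\log r$ and $\|F\|_{\ell^1}\le\sum_x[F](x)$. This proves (2.6).

Next, $[KF](x)\le\sum_y|K(y)|[F](x-y)$ and $\|K\|_{\ell^1}\le C\log r$. Splitting the sum at $|y|=|x|/2$ gives $|K|*w\le C(\log r)w$. The same argument applies to $\nabla\nabla\bar G_\mu$.

The remaining claims follow from Jensen's inequality, (2.4), (2.5), and the bound $w(x+y)\le\langle y/r\rangle^{d+1}w(x)$. $\square$

The operator $KV$ itself need not be small. However, its output varies slowly, and homogenization makes $V$ small between slowly varying functions. Let $\Pi=I-\mathbb E$ and $\chi(x)=(1-|x|/r)_+$.

**Proposition 2.3.** *There is $\delta\in(0,1)$, independent of $\beta$, such that $F\prec1$ implies*
$$KVKVF\prec r^{-\delta},\qquad KV\Pi KVF\prec r^{-\delta}.$$
*Also $KV(\chi e_i)\prec r^{-\delta}$. The same statements hold for $\tilde V$.*

*Proof.* Let $s\in[r^{1/2},r]$, to be chosen below. Let $\zeta$ be the multiple of $(1-|x|/s)_+$ with $\sum\zeta=s^d$, and let $P$ be convolution with $s^{-d}\zeta$.

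**Step 1.** We claim that, for some $\alpha_1\in(0,1]$,
$$F\prec1\quad\Longrightarrow\quad (I-P)KVF\prec(s/r)^{\alpha_1}.\tag{2.7}$$

In case (N) we use the discrete Krylov–Safonov estimate [KT]. It states that if $|u|\le1$ and $|Lu|\le r^{-2}$ in $B_{2r}(x)$, then
$$|u(x+h)-u(x)|\le C(|h|/r)^{\alpha_1}\qquad\text{for }|h|\le r.$$
The function $u=VF$ satisfies $u\prec1$ and $r^2Lu=u-\sum_ib_iF_i\prec1$. Thus $(I-P)VF\prec(s/r)^{\alpha_1}$. Since $K$ commutes with $P$, (2.7) follows.

In case (D), $KVF=-\theta\nabla\bar G_\mu T\nabla^*bF$, and $T\nabla^*bF\prec r^{-1}$ by (2.4). Hence $\nabla KVF\prec r^{-1}$, which gives (2.7) with $\alpha_1=1$.

**Step 2.** We claim that, for some $\alpha_2\in(0,1)$ and all $p<\infty$,
$$\sup_x\|PV(\zeta e_i)(x)\|_{L^p}\le C_ps^{-\alpha_2}.\tag{2.8}$$

In case (N),
$$V(\zeta e_i)(x)=\sum_{n\ge0}\frac{\lambda}{(1+\lambda)^{n+1}}E^x_\omega[b_i(X_n)\zeta(X_n)].$$
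Divide time into intervals of length $n_0=\lfloor\sqrt s\rfloor$. Within each interval, $\zeta(X_n)$ changes by $O(n_0/s)$ and the geometric weight changes by a factor $1+O(\lambda n_0)$. By the Markov property,
$$|V(\zeta e_i)(x)|\le Cs^{-1/2}+C\max_{y\in B_s}\Big|\frac1{n_0}\sum_{n<n_0}E^y_\omega[b_i(X_n)]\Big| .$$
Theorem 1.1 and a union bound give (2.8).

In case (D), take $\phi,\sigma$ from (1.1) with $e=e_i$. Put
$$\Xi=\max_{B_{2s}}(|\phi|+|\sigma|),\qquad J_j=\sum_l\nabla_l^*(\zeta\sigma_{jl}).$$
By the product rule,
$$b\zeta e_i=J-a\nabla(\zeta\phi)+Y,\qquad |Y|\le Cs^{-1}\Xi\,\mathbf 1_{B_{2s}} .$$
Skew-symmetry gives $\nabla^*J=0$, so $QJ=J$. Also $Qa\nabla(\zeta\phi)=a\nabla T(\zeta\phi)$. On $\ell^2$ we have $\|\nabla T\|\le C/r$ and $\|Q\|\le C$. Therefore
$$\|V(\zeta e_i)+J\|_{\ell^2}\le Cs^{d/2-1}\Xi .$$
Summation by parts gives $|PJ|\le C\Xi/s$, and $\|P\|_{\ell^2\to\ell^\infty}\le Cs^{-d/2}$. Hence $|PV(\zeta e_i)|\le C\Xi/s$. By (1.1), $\|\Xi\|_{L^p}\le C_ps^{1/2}$, and (2.8) follows.

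**Step 3.** The kernel of $P\tilde VP$ is supported in $|x-y|\le3\rho$. By (2.5), (2.8) and stationarity, its entries are $O(s^{-d-\alpha_2})$ in every $L^p$. A maximum over polynomially many entries costs only a factor $r^\varepsilon$. Hölder's inequality therefore gives
$$F\prec1\quad\Longrightarrow\quad PVPF\prec(r/s)^ds^{-\alpha_2}.\tag{2.9}$$

Choose $s=r^{1-\alpha_2/(4d)}$ and $\delta=\alpha_1\alpha_2/(4d)$. The right sides of (2.7) and (2.9) are then at most $r^{-\delta}$.

For $A\in\{I,\Pi\}$, two applications of (2.7) give
$$KVAKVF-K(PVP)AKVF\prec r^{-\delta}.$$
The second term is $\prec r^{-\delta}$ by (2.9). The same argument applies to $KV(\chi e_i)$, since $(I-P)\chi\prec s/r$. Finally, Lemma 2.2 allows $V$ to be replaced by $\tilde V$. $\square$

### 2.3 Truncating the series and removing the mass

To include $d=2$, we work with
$$\mathcal H_\mu=(\mu-\bar L)\mathcal G_\mu .$$
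Let $\tilde S$ be $S$ with $V$ replaced by $\tilde V$. On deterministic functions define the convolution operators
$$W_n=\mathbb E\,\tilde S^n,\qquad Z_n=\mathbb E\,\tilde S(\Pi\tilde S)^{n-1},\qquad \Sigma_n=\mathbb E\,\tilde V(K\Pi\tilde V)^{n-1}.$$
Here $\mathbb E$ and $\Pi$ act on everything to their right.

Scalar convolutions commute. Writing $\operatorname{tr}$ for the trace over vector indices, we thus have for $n\ge1$
$$W_n=\operatorname{tr}\mathbb E(K\tilde V)^n=\operatorname{tr}\mathbb E(\tilde VK)^n,\qquad Z_n=\operatorname{tr}(K\Sigma_n).\tag{2.10}$$
Insert $I=\mathbb E+\Pi$ between the factors of $\tilde S^n$, and group the terms by the position of the leftmost inserted $\mathbb E$. This gives
$$W_n=\sum_{j=1}^nZ_j*W_{n-j},\qquad W_0=\delta_0 .\tag{2.11}$$

**Proposition 2.4.**

*(a) $\|W_n\|_{\ell^1}+\|Z_n\|_{\ell^1}\le C_nr^{d+2-\delta n/2}$.*

*(b) For every $M$ there is $N_0$, independent of $\beta$, such that for each $N\ge N_0$,*
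$$\Big\|\mathcal H_\mu-\delta_0-\frac{\lambda-\bar L}{\lambda-\mu}\sum_{n=1}^NW_n\Big\|_{\ell^1}\le Cr^{-M}.$$

*(c) $|\hat{\mathcal H}_\mu(k)-1|\le Cr^{-\delta/2}$ for $|k|\le1/r$.*

*Proof.* Since $\delta_0e_i\prec1$, part (a) follows from (2.10), Proposition 2.3 and (2.6).

For (b), iterate Lemma 2.1, apply $(\lambda-\mu)^{-1}(\mu-\bar L)$, and average. For every $N'$ this gives
$$\mathcal H_\mu=\delta_0+\frac{\lambda-\bar L}{\lambda-\mu}\sum_{n=1}^{N'-1}\mathbb ES^n\delta_0+\frac{\mu-\bar L}{\lambda-\mu}\,\mathbb E\big[(I+(\lambda-\mu)G_\mu)S^{N'}\delta_0\big].$$
By (2.3), $D_2\bar G_\mu\delta_0\prec\mu^{-d-2}$ and $\|G_\mu\|_{\ell^1\to\ell^1}\le C\mu^{-d-2}$. By (2.1) and Proposition 2.3, the last term is therefore $O(r^{-M})$ in $\ell^1$ for some $N'>N$ depending on $\beta$.

Lemma 2.2 lets us replace each $\mathbb ES^n$ by $W_n$. By (a), the terms with $N<n<N'$ contribute $O(r^{d+4-\delta N/2})$. This proves (b).

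For (c), Proposition 2.3 gives $(K\tilde V)^n(\chi e_i)\prec r^{-\delta}$ for every $n\ge1$. Hence $|\hat W_n\hat\chi|\le Cr^{d-\delta/2}$ by (2.6). For $|k|\le1/r$ we have $\hat\chi(k)\ge cr^d$ and $(\lambda+\ell(k))/(\lambda-\mu)\le C$. Now apply (b). $\square$

Define the massless truncated series by
$$W_n^0=\operatorname{tr}\mathbb E(\tilde VK^0)^n,\qquad \mathcal H^{(r)}=\delta_0+(I-r^2\bar L)\sum_{n=1}^NW^0_n .$$

**Proposition 2.5.** *There are $\mathcal H\in\ell^{4/3}$ and $c>0$ such that $\|\mathcal H_\mu-\mathcal H\|_{\ell^{4/3}}\le C\mu^c$ as $\mu\downarrow0$. For every $M$ there is $N$ such that*
$$\|\mathcal H-\mathcal H^{(r)}\|_{\ell^{4/3}}\le Cr^{-M}.$$

*Proof.* Replace the factors $K$ by $K^0$ one at a time. By (2.2), $|W_n-W_n^0|$ is bounded by a convolution of

- $n$ copies of $C\mathbf 1_{B_\rho}$,
- $n-1$ copies of $C\langle x\rangle^{-d}$, which lies in $\ell^p$ for every $p>1$, and
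- one copy of $C\mu^{1/8}\langle x\rangle^{1/4-d}$, which lies in $\ell^{6/5}$.

Young's inequality gives $\|W_n-W_n^0\|_{\ell^{4/3}}\le C\rho^{dn}\mu^{1/8}$. It also gives absolute convergence of the sums defining $W_n^0$.

Given $M>0$, choose $N$ by Proposition 2.4(b), and then choose $\beta$ large. We obtain
$$\|\mathcal H_\mu-\mathcal H^{(r)}\|_{\ell^{4/3}}\le Cr^{-M}\qquad\text{for }r^{-\beta}\le\mu\le2r^{-\beta}.$$
Thus $\|\mathcal H_\mu-\mathcal H_{\mu'}\|_{\ell^{4/3}}\le C\mu^{M/\beta}$ whenever $\mu\le\mu'\le2\mu$ and $\mu$ is small. Summing over dyadic values of $\mu$ proves both claims. $\square$

## 3 The complete asymptotic expansion

We first expand $\mathcal H^{(r)}$ for fixed $r$. The coefficients depend on $r$, and we bound them only by large powers of $r$. This suffices because all these expansions approximate the same kernel $\mathcal H$.

### 3.1 Asymptotics of graph sums

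Choose $\chi_0\in C_c^\infty((-2\pi,2\pi)^d)$ whose translates by $2\pi\mathbb Z^d$ sum to $1$. The formula
$$K^0(x)=(2\pi)^{-d}\int_{\mathbb R^d}\chi_0(k)\frac{\hat D_2(k)\hat D_1(k)}{\ell(k)}e^{ik\cdot x}\,dk$$
extends $K^0$ to $\mathbb R^d$. The symbol here expands in homogeneous terms of degrees $0,1,2,\dots$.

By the proof of Lemma A.1, $K^0$ expands at infinity in homogeneous terms of degrees $-d,-d-1,\dots$, and this expansion can be differentiated termwise. Equivalently,
$$K^0(x)=|x|^{-d}\,\mathsf k(1/|x|,x/|x|),\qquad \mathsf k\in C^\infty([0,1]\times S^{d-1}).$$

Take $\psi\in C_c^\infty((1,2))$ with $\int\psi(t)\,dt/t=1$. Split $K^0=K^\flat+K^\sharp$, where
$$K^\sharp(x)=\int_0^{1/\rho}\psi(s|x|)K^0(x)\frac{ds}s=\int_0^{1/\rho}s^d\varphi(s,sx)\frac{ds}s .\tag{3.1}$$
The function $\varphi(s,y)=\psi(|y|)|y|^{-d}\mathsf k(s/|y|,y/|y|)$ is smooth on $[0,1]\times\mathbb R^d$ and is supported in $|y|\le2$. The kernel $K^\flat$ is bounded and is supported in $|x|\le2\rho$.

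Let $\Gamma$ be a connected directed multigraph with $m$ edges, loops allowed. Assume that its edges form a path, using each edge once, from a vertex $v_*$ to a different vertex $v_0$. For each edge $e$, fix an entry $K_e$ of $K^\sharp$ and a shift $h_e\in\mathbb Z^d$ with $|h_e|\le C_0\rho$. Set
$$I(x)=\sum\prod_eK_e(x_e+h_e).$$
The sum runs over all placements of the vertices in $\mathbb Z^d$ with $v_*$ at $x$ and $v_0$ at $0$. The vector $x_e$ is the position of the tail of $e$ minus that of its head.

**Lemma 3.1.** *For every $M\ge d$, with $\tau=|x|/\rho\ge1$,*
$$\Big|I(x)-\sum_{n=d}^M\sum_{l<m}c_{n,l}(x/|x|)\,\tau^{-n}(\log\tau)^l\Big|\le C\tau^{-M-1/2}.$$
*The functions $c_{n,l}$ are smooth. The constant $C$ and each $C^j$ norm of each $c_{n,l}$ are bounded uniformly in $\rho$ and in the shifts.*

*Proof.* **Step 1. Sectors.** Insert (3.1) for every edge, and split the integral according to the ordering of the variables $s_e$. In one such sector, label the edges so that
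$$s_0:=1/\rho>s_1>\dots>s_m,\qquad\text{and set}\quad t_i=s_i/s_{i-1}\in(0,1).$$

Build a spanning tree $\mathcal T$ by examining the edges in order and keeping each one that creates no cycle. The ends of a discarded edge $f$ are then joined by tree edges with labels less than $f$.

Let $j$ be the largest label on the tree path from $v_*$ to $v_0$, and put $\mathcal T'=\mathcal T\setminus\{j\}$. The placements are in bijection with the choices of $x_i\in\mathbb Z^d$ for $i\in\mathcal T'$.

We note that $m\notin\mathcal T'$. Indeed, if $m\in\mathcal T$, then $m$ is a bridge of $\Gamma$. The path formed by all the edges crosses this bridge exactly once, so the bridge separates $v_*$ from $v_0$. Thus $m=j$.

**Step 2. Summation.** Set $y=s_jx$ and $y_i=s_ix_i$ for $i\in\mathcal T'$. The vector $x_j$ is a signed sum of $x$ and of some $x_i$ with $i\in\mathcal T'$, $i<j$. For $f\notin\mathcal T$, the vector $x_f$ is a signed sum of some $x_i$ with $i\in\mathcal T$, $i<f$.

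Hence every $s_ex_e$ is linear in $(y,(y_i))$, with coefficients that are polynomials in $t$. Also $s_eh_e=t_1\cdots t_e\,h_e/\rho$.

The product of the factors $\varphi$ is therefore a smooth function of $t\in[0,1]^m$, $y$ and $(y_i)$. Its derivatives are uniformly bounded. It is supported where $|y|$ and all $|y_i|$ are at most $C$.

For $F\in C_c^\infty(\mathbb R^d)$, Poisson summation gives
$$s^d\sum_{x\in\mathbb Z^d}F(sx)=\sum_{\xi\in2\pi\mathbb Z^d}\hat F(\xi/s).$$
The right side is smooth in $s\in[0,1]$, jointly with any smooth parameters of $F$. Each of its derivatives is controlled by finitely many derivatives of $F$.

Apply this successively to the variables $y_i$. The sum over placements becomes $\Phi(t,s_jx)\prod_{i\in\mathcal T'}s_i^{-d}$. Here $\Phi$ has uniformly bounded derivatives, and uniformly bounded support in its last argument.

Writing $x=\rho\tau\vartheta$ with $|\vartheta|=1$, the sector contributes $\rho^{-n_1}J(\tau)$, where
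$$J(\tau)=\int_{[0,1]^m}\Phi(t,t_1\cdots t_j\tau\vartheta)\prod_it_i^{n_i-1}\,dt,\qquad n_i=d\cdot\#\{f\ge i:f\notin\mathcal T'\}.$$
By Step 1, $n_i\ge d$ for every $i$. The same computation with a smooth majorant of $|\varphi|$ justifies the exchanges of sums and integrals.

**Step 3. Mellin transform.** Let
$$\tilde\Phi(t,z,\vartheta)=\int_0^\infty u^{z-1}\Phi(t,u\vartheta)\,du .$$
This function is holomorphic for $\operatorname{Re}z>0$ and smooth in $(t,\vartheta)$. By integration by parts in $\log u$, it and its derivatives decay faster than any power of $|\operatorname{Im}z|$ on closed vertical strips in that half-plane.

For $0<\operatorname{Re}z<d$,
$$\int_0^\infty\tau^{z-1}J(\tau)\,d\tau=\int_{[0,1]^m}\tilde\Phi(t,z,\vartheta)\prod_{i\le j}t_i^{n_i-z-1}\prod_{i>j}t_i^{n_i-1}\,dt .$$
Repeated integration by parts in $t_1,\dots,t_j$ continues the right side meromorphically to $\operatorname{Re}z>0$. Its poles lie at integers $n\ge d$ and have order at most $j$. The rapid decay persists.

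Apply Mellin inversion and move the contour to $\operatorname{Re}z=M+\frac12$. The residues give the stated terms, and the new contour integral gives the remainder. All bounds involve only derivatives of $\Phi$, so they are uniform. $\square$

### 3.2 Proof of Theorem 1.3

Fix an integer $M>d$ and put $R=r^2$. By Proposition 2.5 we can fix $N$ so that $\|\mathcal H-\mathcal H^{(r)}\|_\infty\le CR^{-M}$.

**Step 1. Reduction to graph sums.** Omitting the finitely many vector indices,
$$W_n^0(x)=\sum\mathbb E\Big[\prod_{i=1}^n\tilde V(x_i,y_i)\Big]\prod_{i=1}^nK^0(y_i-x_{i+1}),\qquad x_1=x,\quad x_{n+1}=0 .$$

Write the expectation as a sum, over partitions of $\{1,\dots,n\}$, of products of joint cumulants. Each cumulant is bounded and translation invariant. It vanishes when its variables split into two independent groups. By (A1), it therefore vanishes unless the corresponding points $x_i$ have diameter at most $3n\rho$.

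Add $\{n+1\}$ as a further block. Split each $K^0$ into $K^\flat+K^\sharp$, and merge blocks that are joined by a factor $K^\flat$. Within each resulting class, all the points $x_i,y_i$ lie within distance $C\rho$ of each other.

Fix the relative positions within each class. There are at most $C\rho^{2dn}$ choices. The cumulants and the factors $K^\flat$ are now constants.

If $1$ and $n+1$ belong to the same class, the term vanishes for $|x|>C\rho$. Otherwise the remaining sum is as in Lemma 3.1. Its vertices are the classes, and its edges are the factors $K^\sharp$.

Applying $I-r^2\bar L$ replaces the last factor $K^0$ by $K^0+r^2D_2D_1$. This only adds a kernel of bounded range and size $Cr^2$ to its part $K^\flat$.

For $|x|\ge R$ we have $|x|/\rho\ge R^{1/3}$. Apply Lemma 3.1 to a sufficiently high order $M'\ge M$, independent of $R$. We obtain a function $A_R=\sum_{n=d}^{M'}A_{R,n}$, where $A_{R,n}$ is log-homogeneous of degree $-n$ with powers of the logarithm less than $N$, such that
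$$|\mathcal H(x)-A_R(x)|\le CR^{-M}\qquad(x\in\mathbb Z^d,\ |x|\ge R),\tag{3.2}$$
$$|\partial^\gamma A_R(x)|\le C_\gamma R^{C_1-|\gamma|}\qquad(x\in\mathbb R^d,\ |x|\ge R).\tag{3.3}$$
The exponent $C_1$ depends on $N$ and $M'$, but not on $\gamma$.

**Step 2. Matching the scales.** Let $R$ be a large power of $2$, and put $\Delta_R=A_{2R}-A_R$. By (3.2), $\Delta_R=O(R^{-M})$ at lattice points with $|x|\ge2R$.

Polynomial interpolation on a grid of $l^d$ neighboring lattice points, together with (3.3), gives
$$|\Delta_R(x)|\le C_l(R^{-M}+R^{C_1-l})\qquad\text{for all real }x\text{ with }3R\le|x|\le6R .$$
Take $l$ large. On the annulus $3\le|x|\le6$, the function $\Delta_R(R\,\cdot)$ is then $O(R^{-M})$ in $C^0$ and $O(R^{C_1})$ in every $C^l$. Interpolation between these norms shows that it is $O(R^{1/2-M})$ in every $C^j$.

The finitely many functions $\tau^{-n}(\log\tau)^l$ that occur are linearly independent on $[3,6]$. Each angular coefficient of $\Delta_R(R\,\cdot)$ therefore satisfies the same bound.

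Let $\|f\|_{R'}$ denote the $C^j$ norm of $f(R'\cdot)$ on $\{1\le|x|\le2\}$. Rescaling gives
$$\|A_{2R,n}-A_{R,n}\|_{R'}\le C_jR^{1/2-M}(R/R')^n\langle\log(R/R')\rangle^N .\tag{3.4}$$

Let $R'$ be a large power of $2$.

- If $n<M$, sum (3.4) over dyadic $R\ge R'$. The functions $A_{R,n}$ converge to a log-homogeneous function $\mathcal H_{-n}$, and $\|\mathcal H_{-n}-A_{R',n}\|_{R'}\le CR'^{1/2-M}$.
- If $n\ge M$, sum (3.4) from a fixed initial scale up to $R'$. This gives $\|A_{R',n}\|_{R'}\le CR'^{1/2-M}$.

Together with (3.2), these bounds give $\mathcal H-\sum_{d\le n<M}\mathcal H_{-n}=O(|x|^{1/2-M})$. By uniqueness the terms do not depend on $M$. Thus $\mathcal H\sim\sum_{n\ge d}\mathcal H_{-n}$.

**Step 3. Conclusion.** By Lemma A.1(ii), $\hat{\mathcal H}$ is smooth away from $0$ and $\hat{\mathcal H}\sim\sum_{n\ge0}h_n$.

Take $\mu=r^{-\beta}$ with $\beta$ large. Propositions 2.4(c) and 2.5 show that $\hat{\mathcal H}(k/r)\to1$ in $L^2(\{\frac12<|k|<1\})$. Since $h_0(k/r)$ is a polynomial in $\log r$, this forces $h_0=1$.

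Now $\hat{\mathcal G}_\mu=\hat{\mathcal H}_\mu/(\mu+\ell)$ converges in $L^2_{\rm loc}(\mathbb T^d\setminus\{0\})$ to $\hat{\mathcal G}=\hat{\mathcal H}/\ell$. This function has the required expansion.

Suppose $d\ge3$. Then $1/(\mu+\ell)\to1/\ell$ in $L^{4/3}$, and $\hat{\mathcal H}_\mu\to\hat{\mathcal H}$ in $L^4$ by the Hausdorff–Young inequality. Hence $\hat{\mathcal G}_\mu\to\hat{\mathcal G}$ in $L^1(\mathbb T^d)$. By monotone convergence, the kernel of $\hat{\mathcal G}$ is $\mathbb E\,G_0(x,0)$. Lemma A.1(i) gives its expansion. $\square$

## 4 Locality of the effective operator

### 4.1 Decay of the irreducible terms

**Lemma 4.1.** *For every $n$, we have $|\Sigma_n(x)|\le C_n(\log r)^{2n}\langle x/\rho\rangle^{-3d}$.*

*Proof.* Tile $\mathbb Z^d$ by the cubes $\square_z=\rho z+[0,\rho)^d$, $z\in\mathbb Z^d$, and put $V_z=\mathbf 1_{\square_z}\tilde V$. Then
$$\Sigma_n(x)=\sum_{z_1,\dots,z_n}\mathbb E\big[V_{z_1}K\Pi V_{z_2}\cdots K\Pi V_{z_n}\delta_0\big](x).\tag{4.1}$$
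The index $z_1$ is determined by $x$, and $|z_n|_\infty\le1$.

The operator $V_z$ is bounded on $\ell^q$ and reads only values in $\square_z$ and the adjacent cubes. The operator $\Pi$ has norm at most $2$ on $L^\infty(\mathbb P;\ell^q)$. By (2.2), each summand is thus at most
$$C\prod_{i<n}\varpi(z_i-z_{i+1}),\qquad \varpi(z)=(\log r)\langle z\rangle^{-d}\langle\mu z\rangle^{-1}.$$
Note that $\|\varpi\|_{\ell^1}\le C\log^2r$. This proves the lemma when $D:=|z_1-z_n|_\infty\le5n$. Assume from now on that $D>5n$.

Say that $i$ and $i'$ are *linked* if $|z_i-z_{i'}|_\infty\le4$. We claim that a summand vanishes if, for some $i<n$, no link joins $\{1,\dots,i\}$ to $\{i+1,\dots,n\}$.

Indeed, by (A1), the field $\Pi V_{z_{i+1}}\cdots V_{z_n}\delta_0$ then has conditional mean zero given $V_{z_1},\dots,V_{z_i}$. Each of the operators $K$, $\Pi$ and $V_{z_1},\dots,V_{z_i}$ preserves this property. This proves the claim.

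Consider a nonzero summand, and call the pairs $\{i,i+1\}$ *steps*. Form a graph on $\{1,\dots,n\}$ from all links and all steps with $|z_i-z_{i+1}|_\infty<D/n$. In this graph, $1$ and $n$ are not connected. Add the other steps one at a time, whenever doing so does not connect $1$ to $n$.

The resulting graph has exactly two components, one containing $1$ and the other containing $n$. All steps between them have length at least $D/n$, and their number is odd. By the claim, this number is not $1$. So at least three steps join the components, and they contribute a factor $C(\log r)^3D^{-3d}$.

Choose a spanning tree in each component, and bound the unused steps by $\log r$. Sum over positions along the two trees, rooted at $1$ and $n$. Each tree edge costs at most $C\log^2r$. The number of choices of trees depends only on $n$, and the lemma follows. $\square$

### 4.2 Proof of Theorem 1.4

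Put $R=r^{16d+8}$ and consider the shell $1/R<|k|<2/R$. Take $N$ large, and then take $\mu=r^{-\beta}$ with $\beta$ large.

**Step 1. An approximate Dyson equation.** Let $W=\sum_{n=0}^NW_n$, $Z=\sum_{n=1}^NZ_n$ and $\Sigma=\sum_{n=1}^N\Sigma_n$. By (2.11) and Proposition 2.4(a),
$$(1-\hat Z)\hat W=1+O(r^{2d+4-\delta N/2}).$$
Define
$$\Theta=(\mu+\ell)\hat Z=\theta\operatorname{tr}(\hat D_2\hat D_1\hat\Sigma).$$
Take the Fourier transform in Proposition 2.4(b) and multiply by $1-\hat Z=O(r^{d+2})$. For $N$ large, we get
$$(\mu+\ell-\Theta)\hat{\mathcal G}_\mu=1+\frac{\Theta}{\lambda-\mu}+O(R^{-2d-2}).\tag{4.2}$$

**Step 2. Polynomial approximation.** Lemma 4.1 gives
$$\sum_x\langle x\rangle^{2d-1/4}|\Sigma(x)|\le Cr^{4d}.$$
The entries of $\hat D_2\hat D_1$ are trigonometric polynomials that vanish to second order at $0$. Hence $|\Theta|\le Cr^{4d}|k|^2$. Moreover, $\Theta$ differs from a polynomial of degree at most $2d+1$ by $O(r^{4d}|k|^{2d+7/4})$.

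On the shell, this error is $O(R^{-2d-3/2})$, and $|\Theta|/(\lambda-\mu)\le CR^{-7/4}$. Equation (4.2) therefore gives
$$1/\hat{\mathcal G}_\mu=(\mu+\ell-\Theta)\sum_{i=0}^{2d}\Big(\frac{-\Theta}{\lambda-\mu}\Big)^i+O(R^{-2d-2}).$$
Replace $\ell$ and $\Theta$ by their polynomial approximations of degree at most $2d+1$. We find a polynomial $p_R$, of degree at most $(2d+1)^2$, with $|1/\hat{\mathcal G}_\mu-p_R|\le CR^{-2d-3/2}$ on the shell.

Both $\hat{\mathcal H}_\mu$ and $\hat{\mathcal H}$ equal $1+o(1)$ there. Thus
$$|1/\hat{\mathcal G}_\mu-\Lambda|\le C\big(\mu+|\hat{\mathcal H}_\mu-\hat{\mathcal H}|\big).$$
For $\beta$ large, Proposition 2.5 now yields
$$\|(\Lambda-p_R)(\cdot/R)\|_{L^2(\{1<|k|<2\})}\le CR^{-2d-3/2}.\tag{4.3}$$

**Step 3. Identification of the terms.** Let $n\le2d+1$, and assume inductively that the terms of $\Lambda$ of degree less than $n$ are polynomials. Work in $L^2(\{1<|k|<2\})$ modulo the polynomials of degree at most $(2d+1)^2$.

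By (4.3), $R^n\Lambda_n(\cdot/R)$ tends to $0$ in this quotient. It is a polynomial in $\log R$, so it vanishes identically. Taking $R=1$ shows that $\Lambda_n$ agrees with a polynomial on the annulus.

By analyticity along rays, the two agree everywhere. A polynomial that is log-homogeneous of degree $n$ is homogeneous of that degree. $\square$

### 4.3 Proof of Corollary 1.5

(i) Since $\hat{\mathcal G}_\mu\to\hat{\mathcal G}$ in $L^1(\mathbb T^d)$,
$$\mathbb Eu_R(x)=(2\pi)^{-d}\int_{\mathbb R^d}R^{-2}\hat{\mathcal G}(\xi/R)\hat f(\xi)e^{i\xi\cdot x/R}\,d\xi .$$
The region $|\xi|>R$ contributes $O(R^{-M})$ for every $M$.

By Theorem 1.4, the terms $g_{-2},\dots,g_{2d-3}$ are homogeneous. For $|\xi|\le R$, Theorem 1.3 gives
$$R^{-2}\hat{\mathcal G}(\xi/R)=\sum_{j<2d}R^{-j}g_{j-2}(\xi)+O\big(R^{-2d}|\xi|^{2d-2}\langle\log(|\xi|/R)\rangle^m\big).$$
Comparing degrees in $\Lambda\hat{\mathcal G}=1$ shows that $g_{j-2}\hat f$ is the Fourier transform of $\bar u_j$. Integration proves the claim.

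(ii) In case (D), $-L\le\kappa^{-1}\nabla^*\nabla$ on $\ell^2$. Hence $\hat{\mathcal G}\ge\kappa|\hat\nabla|^{-2}$, and $\Lambda$ is smooth on $\mathbb T^d\setminus\{0\}$.

Choose a finitely supported matrix kernel $\mathcal A_0$ such that the symbol of $\nabla^*\mathcal A_0\nabla$ has Taylor polynomial $\Lambda_2+\dots+\Lambda_{2d+1}$ to order $2d+1$. Let $\mathcal R$ be $\Lambda$ minus this symbol, and set
$$\hat{\mathcal A}=\hat{\mathcal A}_0+\mathcal R|\hat\nabla|^{-2}I .$$
The last term has an expansion that starts in degree $2d$. Lemma A.1(i) gives the required decay. $\square$

### 4.4 Proof of Theorem 1.6

Let $\xi(x)$ be independent symmetric signs. Take
$$a=\tfrac1{2d}\big(I+t\xi\operatorname{diag}(1,-1,0,\dots,0)\big)\ \ \text{in case (N)},\qquad a=(1+t\xi)I\ \ \text{in case (D)}.$$
Then $L=L_0+tD_1'\xi D_2'$, where $L_0$ is a multiple of the Laplacian. In case (N), $D_1'=I$ and $D_2'=(\nabla_1^2-\nabla_2^2)/(2d)$. In case (D), $D_1'=-\nabla^*$ and $D_2'=\nabla$.

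**Step 1. Analyticity in $t$.** The operators $D_2'(\mu-L_0)^{-1}D_1'$ are uniformly bounded on $\ell^2$. As $\mu\downarrow0$, they converge strongly to an operator $K'$.

For small $|t|$ the ordinary Born series converges. Apply the recursion (2.11) to that series and let $\mu\downarrow0$. This shows that $1/\hat{\mathcal G}$ is bounded on the torus, with kernel
$$\mathcal M_t=-L_0-\sum_{n\ge1}t^nD_1'\Sigma_n'D_2',\qquad \Sigma'_n=\mathbb E\,\xi(K'\Pi\xi)^{n-1}.$$
We have $\|\Sigma_n'\|_{\ell^2\to\ell^2}\le C^n$. So $\mathcal M_t(x)$ is holomorphic in a disc $|t|<t_0$, and is bounded there uniformly in $x$.

**Step 2. The fourth-order term.** For $x\ne0$, only the crossing pairing contributes to $\Sigma'_4(x)$. Thus
$$\Sigma_4'(x)=K'(x)K'(-x)K'(x).$$
As in Section 3.1, $K'$ has an expansion at infinity that can be differentiated termwise. Up to a nonzero constant, its leading term is
$$K_*=\frac{x_1^2-x_2^2}{|x|^{d+2}}\ \ \text{in case (N)},\qquad K_*=\frac1{|x|^{d}}\Big(I-d\,\frac{xx^T}{|x|^2}\Big)\ \ \text{in case (D)}.$$
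Direct differentiation at $x=e_1$ gives, in the two cases respectively,
$$(\partial_1^2-\partial_2^2)K_*^3=3d(3d+1)+3d+12,$$
$$\sum_{i,j}\partial_i\partial_j(K_*^3)_{ij}=(2d+2)\big[3d-(2d+1)(1+(d-1)^3)\big].$$
Neither number is zero. Set $\Phi_n(t)=n^{3d+2}\mathcal M_t(ne_1)$. It follows that $\Phi_n^{(4)}(0)$ has a nonzero limit as $n\to\infty$.

**Step 3. A contradiction.** Suppose that $\Lambda_{2d+2}$ is a polynomial for all real $t$ with $|t|<t_1$, where $0<t_1<t_0$. By Theorem 1.4 and Lemma A.1(i), $\Phi_n(t)=O(n^{-1/2})$ for each such $t$.

The functions $v_n=\log|\Phi_n|/\log n$ are subharmonic and uniformly bounded above. They satisfy $\limsup v_n\le-\frac12$ on $(-t_1,t_1)$.

Bound $v_n$ by its integral against harmonic measure in the upper and lower half-discs. Near $0$, this measure is almost entirely on the diameter. Fatou's lemma gives $\limsup v_n\le-\frac14$ in a complex neighborhood of $0$.

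By Hartogs' lemma, $v_n\le-\frac18$ on a smaller disc for all large $n$. Cauchy's estimate then gives $\Phi_n^{(4)}(0)\to0$, contradicting Step 2. Since $t_1$ can be arbitrarily small, the theorem follows. $\square$

**Remark 4.2.** We close with three comments on the scope of the results.

1. In case (D), independence beyond a finite range of dependence was used only through (1.1). The bound $C_p\langle x\rangle^{1-\varepsilon}$, for one fixed $\varepsilon>0$, would suffice there.
2. The kernel $\mathcal A$ in Corollary 1.5(ii) is not unique. Our statements concern the operator $\nabla^*\mathcal A\nabla$, which is unique and determines all averaged solutions.
3. We do not determine which powers of the logarithm actually occur. Bounded domains, where boundary layers enter, are not treated.

## Appendix: Fourier transforms of expansions

The following facts are classical; compare [Hö, Sections 3.2 and 7.1]. For a log-homogeneous function $h_n$ of degree $n>-d$, let $\check h_n$ be its inverse Fourier transform on $\mathbb R^d$, restricted to $x\ne0$.

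**Lemma A.1.** *The function $\check h_n$ is log-homogeneous of degree $-d-n$. It is homogeneous if $h_n$ is, and it vanishes if $h_n$ is a polynomial. Moreover:*

*(i) If $h$ is smooth on $\mathbb T^d\setminus\{0\}$ and $h\sim\sum_{n>-d}h_n$, then its kernel has the expansion $\sum_n\check h_n$.*

*(ii) If $H\sim\sum_{n\ge d}H_{-n}$, then $\hat H$ is smooth on $\mathbb T^d\setminus\{0\}$ and has an expansion $\sum_{n\ge0}h_n$.*

*Proof.* A smooth function on $\mathbb R^d\setminus\{0\}$ is log-homogeneous of degree $n$ exactly when a power of $k\cdot\partial-n$ annihilates it. For $n>-d$, this identity also holds for distributions on $\mathbb R^d$. The Fourier transform turns the operator into $-(x\cdot\partial+d+n)$.

Let $\chi_1$ be a smooth cutoff supported in $|k|<1$ and equal to $1$ near $0$. Integration by parts shows that the transform of $(1-\chi_1)h_n$ is smooth for $x\ne0$ and decays rapidly with all its derivatives. This proves the first assertions. It also shows that the transform of $\chi_1h_n$ equals $\check h_n$ at infinity, up to a rapidly decaying error.

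For (i), the function $h-\chi_1\sum_{n<M}h_n$ is of class $C^{M-1}$. Its kernel is therefore $O(|x|^{1-M})$. Since $M$ is arbitrary, the expansion follows. For a compactly supported symbol on $\mathbb R^d$, the same argument applied to $k^\gamma h$ shows that the expansion may be differentiated.

For (ii), we first show that every log-homogeneous function $f$ of degree $-d-n$, with $n\ge0$, has the form $\check h_n$. Extend $f$ to a tempered distribution. A power of $x\cdot\partial+d+n$ maps this extension to a combination of derivatives of the Dirac mass.

The operator acts diagonally on those derivatives, with eigenvalue $n-|\gamma|$ on the derivative of order $\gamma$. After correcting the extension by such derivatives, one further power annihilates it. Its Fourier transform is then the required $h_n$.

Choose such functions for all the terms of $H$. For large $M$, the function $\hat H-\chi_1\sum_{n<M}h_n$ has Fourier coefficients $O(|x|^{1/2-d-M})$. It is therefore of class $C^{M-1}$. Its Taylor expansion at $0$ contributes only homogeneous polynomials. Since $M$ is arbitrary, (ii) follows. $\square$

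## References

[AFL] S. Armstrong, B. Fehrman, J. Lin. Green function and invariant measure estimates for nondivergence form elliptic homogenization. arXiv:2211.13279.

[AL] S. Armstrong, J. Lin. Optimal quantitative estimates in stochastic homogenization for elliptic equations in nondivergence form. *Arch. Ration. Mech. Anal.* 225 (2017).

[AS] S. Armstrong, C. Smart. Quantitative stochastic homogenization of elliptic equations in nondivergence form. *Arch. Ration. Mech. Anal.* 214 (2014).

[B] J. Bourgain. On a homogenization problem. *J. Stat. Phys.* 172 (2018).

[BK] J. Bricmont, A. Kupiainen. Random walks in asymmetric random environments. *Comm. Math. Phys.* 142 (1991).

[CD] J. G. Conlon, M. Dabkowski. On regularity of averaged Green's functions in homogenization of elliptic PDE. arXiv:2610.01656.

[CN] J. G. Conlon, A. Naddaf. Green's functions for elliptic and parabolic equations with random coefficients. *New York J. Math.* 6 (2000).

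[DD] T. Delmotte, J.-D. Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to ∇φ interface model. *Probab. Theory Related Fields* 133 (2005).

[DGL] M. Duerinckx, A. Gloria, M. Lemm. A remark on a surprising result by Bourgain in homogenization. *Comm. Partial Differential Equations* 44 (2019).

[DGO] M. Duerinckx, A. Gloria, F. Otto. The structure of fluctuations in stochastic homogenization. *Comm. Math. Phys.* 377 (2020).

[DLP] M. Duerinckx, M. Lemm, F. Pagano. On Bourgain's approach to stochastic homogenization. Preprint (2024).

[Du] M. Duerinckx. Non-perturbative approach to the Bourgain–Spencer conjecture in stochastic homogenization. *J. Math. Pures Appl.* 176 (2023).

[FGP] J. Fischer, D. Gallistl, D. Peterseim. A priori error analysis of a numerical stochastic homogenization method. *SIAM J. Numer. Anal.* 59 (2021).

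[GNO] A. Gloria, S. Neukamm, F. Otto. Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics. *Invent. Math.* 199 (2015).

[GPT] X. Guo, J. Peterson, H. V. Tran. Quantitative homogenization in a balanced random environment. *Electron. J. Probab.* 27 (2022); arXiv:1903.12151.

[GST] X. Guo, T. Sprekeler, H. V. Tran. Homogenization of non-divergence form operators in i.i.d. random environments. arXiv:2512.04410.

[GT] X. Guo, H. V. Tran. Optimal convergence rates in stochastic homogenization in a balanced random environment. arXiv:2301.01267.

[H] K. Hepp. Proof of the Bogoliubov–Parasiuk theorem on renormalization. *Comm. Math. Phys.* 2 (1966).

[Hö] L. Hörmander. *The Analysis of Linear Partial Differential Operators I.* Springer, 1983.

[KeL] M. Keller, M. Lemm. Asymptotic expansion of the annealed Green's function and its derivatives. Preprint (2021).

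[KiL] J. Kim, M. Lemm. On the averaged Green's function of an elliptic equation with random coefficients. *Arch. Ration. Mech. Anal.* 234 (2019).

[KT] H.-J. Kuo, N. S. Trudinger. Linear elliptic difference inequalities with random coefficients. *Math. Comp.* 55 (1990).

[L] G. F. Lawler. Weak convergence of a random walk in a random environment. *Comm. Math. Phys.* 87 (1982).

[N] S. Neukamm. An introduction to the qualitative and quantitative theory of homogenization. *Interdiscip. Inform. Sci.* 24 (2018).

[SZ] A.-S. Sznitman, O. Zeitouni. An invariance principle for isotropic diffusions in random environment. *Invent. Math.* 164 (2006).
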